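\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Square-Root Composition for Pure Differential Privacy\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With approximate differential privacy, a polynomial-time algorithm can answer
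almost $n^2$ arbitrary counting queries on $n$ records. With pure differential
privacy, the known polynomial-time algorithms stop at $O(n)$ queries. We
determine the true limit up to a logarithmic factor. For records of $d$ bits, we
give a polynomial-time $\eps$-differentially private mechanism that answers $k$
adaptively chosen counting queries with error $\tilde O(\sqrt{kd}/\eps)$.
Assuming exponentially secure pseudorandom generators, we show that polynomial
time requires error $\Omega(\min\{n,\sqrt{kd}/\eps\})$ when $k\ge64d$ and
$n\ge d/\eps$. Our mechanism is the Gaussian mechanism, except that on rare
occasions it first inserts uniformly random records with large weights. The same
device gives a composition theorem: $k$ arbitrary pure private algorithms can be
run on subsamples of one dataset, with pure privacy overall, at a cost of
$O(\sqrt{kd})$ in sample size in place of $O(k)$.
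\end{abstract}

\section{Introduction}
\label{sec:introduction}

A sensitive dataset is rarely analyzed only once. Much of the value of
differential privacy (DP) comes from composition, which bounds the privacy loss
of many analyses in terms of the loss of each~\citep{DMNS06}. The rate at which
this loss grows determines how many analyses a dataset can support.

The two standard forms of DP compose at different rates. Under approximate
DP~\citep{DKMMN06}, the guarantee may fail with a small probability $\delta$,
and the loss of $k$ analyses grows like
$\sqrt{k\log(1/\delta)}$~\citep{DRV10}. Pure DP allows no such failure. Its loss
grows like $k$, and this is exact when the analyses are run
independently~\citep{KOV15}.

Counting queries are the basic test case. Let the dataset have $n$ records of $d$
bits each. The Gaussian mechanism answers almost $n^2$ arbitrary queries under
approximate DP, and \citet{Ullman13} showed that no polynomial-time private
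algorithm answers substantially more if one-way functions exist. Under pure DP,
the Laplace mechanism and its refinement by \citet{SU16} answer only $O(n)$
queries. Far better pure mechanisms exist when time exponential in $d$ is
allowed~\citep{BLR08,HT10}. Recent work has advanced offline pure query
release~\citep{Fitzsimons26,Zou26}, the online release of adaptive linear
queries~\citep{NT26}, and polynomial-time pure algorithms for structured problems
such as two-way marginals~\citep{Structured26}. One can also purify an
approximate mechanism by mixing in a uniformly random output~\citep{LWMW25}, but
for $k$ answers this needs $\delta=2^{-\Omega(k)}$, which cancels the gain. To
our knowledge, the gap between $n$ and $n^2$ for arbitrary queries in polynomial
time has remained open.

\paragraph{Our contributions.} We close this gap by answering the following
question.
\begin{quote}
\emph{How many arbitrary counting queries can a polynomial-time algorithm answer
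accurately under pure differential privacy?}
\end{quote}
For $8d/\eps\le n\le\mathrm{poly}(d)$ and error a small constant fraction of $n$,
the answer is $\tilde\Theta(\eps^2n^2/d)$. The algorithm is unconditional, and
the lower bound assumes exponentially secure pseudorandom generators.
Table~\ref{tab:results} compares our bounds with the earlier ones.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
\hline
\textbf{Setting} & \textbf{Error on $k$ queries} & \textbf{Sample cost of $k$ algorithms}\\
\hline
Approximate DP, known upper bound & $\tilde O(\sqrt{k\log(1/\delta)})$ & $O(\sqrt{k\log(1/\delta)})$\\
Pure DP, known upper bound & $O(k)$ & $O(k)$\\
Pure DP, known lower bound & $\tilde\Omega(\sqrt k+d)$ & $\tilde\Omega(\sqrt k+d)$\\
Pure DP, our upper bound & $O(\sqrt{kd\log k})$ & $O(\sqrt{kd})$\\
Pure DP, our lower bound & $\Omega(\sqrt{kd})$ & $\Omega(\sqrt{kd}/\log k)$\\
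\hline
\end{tabular}
\caption{Bounds for polynomial-time mechanisms on $d$-bit records, with
$k\ge64d$ and constant $\eps$ and failure probability. Errors are in counts and
are capped at $n$. The sample cost is the factor by which the dataset must exceed
the input of one algorithm. The lower bounds use cryptographic assumptions.}
\label{tab:results}
\end{table}

Our starting point is an argument of \citet{HMSV26}, who showed that publishing
the winner of a Single Transferable Vote election becomes intractable under pure
DP; see also \citet{GH22}. A private algorithm must give probability about
$e^{-\eps t}$ to any outcome that is likely on a dataset $t$ changes away, even
if it cannot find that dataset. In their reduction the changed ballots encode a
satisfying assignment, so meeting this obligation solves SAT. We apply the idea
to a dataset that differs from the input by $t$ copies of one unknown record. An
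efficient algorithm can always guess that record with probability $2^{-d}$.
Guessing therefore meets the obligation when $t$ is above roughly $d/\eps$, and
fails to meet it below. Our upper and lower bounds come from the two sides of
this threshold.

Our first contribution is a mechanism that does the guessing. With a small
probability $\beta$, it adds a few uniformly random \emph{decoy} records to the
dataset, each with weight about $\pm d/\eps$. It then runs the Gaussian
mechanism. We prove that the result is pure DP with noise of scale
$\sqrt{2k\ln(2^{d+1}/\beta)}/\eps$, even when the queries are adaptive
(Theorem~\ref{thm:gaussian}). For fixed queries, an error of this order was known
from \citet{HT10}; the gain is that the running time drops from exponential to
polynomial in $d$.

Our second contribution is the matching computational lower bound
(Theorem~\ref{thm:lower}). It also separates pure from approximate DP on
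computational grounds. For some dataset sizes, the queries can be answered
efficiently with approximate DP and inefficiently with pure DP, but not
efficiently with pure DP.

Decoys are not limited to linear queries. We show that $k$ \emph{arbitrary}
$1$-DP algorithms, used as black boxes, can each receive an
$\Omega(\eps/\sqrt{kd})$ fraction of the data while the whole interaction stays
$\eps$-DP (Theorem~\ref{thm:composition}). For statistical tasks, this gives pure
DP the benefit of advanced composition, with the record length in the role of
$\log(1/\delta)$.

Several ingredients have precedents. \citet{Fitzsimons26} obtains pure DP from a
multiplicative-weights transcript through an information-theoretic likelihood
envelope, analyzed by Maurey's sparsification. \citet{Zou26} smooths the input
with Laplace noise, and fake users appear in the shuffle model~\citep{CZ22}. The
convexity property that we use is classical for Gaussian mixtures (see, e.g.,
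\citealp{EL18}), and our choice of parameters mirrors the conversion from
concentrated to approximate DP~\citep{BS16}. Our lower bound uses the encrypted
fingerprinting queries of \citet{Ullman13}, a score in the style of
\citet{Tardos08} and \citet{BSU17}, and the duplicated records of \citet{SU16}.

\medskip\noindent
\textbf{Organization.} Section~\ref{sec:prelim} fixes notation, and
Section~\ref{sec:decoys} introduces decoys. Section~\ref{sec:queries} treats
counting queries, and Section~\ref{sec:composition} treats general composition.
The main text sketches the arguments, and the appendix proves each in full.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Datasets and Queries}

Records come from a finite universe $\cX$ of size $N$. In statements about
running time, $\cX=\{0,1\}^d$. A \emph{dataset} is a finite multiset of records.
Algorithms receive it as a list, and we analyze it through its histogram
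$h\in\bbZ_{\ge0}^{\cX}$. We write $e_x$ for the histogram of the single record
$x$. A \emph{$\kappa$-subsample} keeps each copy of each record independently
with probability $\kappa$.

For $f:\cX\to\bbR^m$ and $h\in\bbZ^{\cX}$, let $f(h)=\sum_xh_xf(x)$. We call $f$ a
\emph{sum query} if $\|f(x)\|_2\le1$ for all $x$, and a \emph{counting query} if
it takes values in $\{0,1\}$. Counting queries are given as Boolean circuits.

A mechanism interacts with an analyst for $k$ rounds. In each round, the analyst
submits a query, which may depend on the earlier answers, and the mechanism
answers it.

\begin{definition}[Usefulness]
A mechanism for $k$ counting queries is $(\tau,\gamma)$-useful if, for every
analyst and every dataset with at most $n$ records, all $k$ answers are within
$\tau$ of their true values with probability at least $1-\gamma$.
\end{definition}

\subsection{Differential Privacy}

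Two datasets are \emph{neighbors} if one is obtained from the other by adding a
record. Using replacement of a record instead changes $\eps$ by at most a factor
of two.

\begin{definition}[Pure DP; \citealp{DMNS06}]
A mechanism $\cM$ is $\eps$-DP if
$\Pr[\cM(h)\in O]\le e^\eps\Pr[\cM(h')\in O]$ for every analyst, all neighbors
$h,h'$, and every set $O$ of transcripts.
\end{definition}

It suffices to consider deterministic analysts, so a transcript is just the
sequence of answers $y=(y_1,\ldots,y_k)$. Transcripts have densities with respect
to Lebesgue or counting measure throughout. Applying the definition $t$ times
gives \emph{group privacy}: if $\|h-h'\|_1\le t$, then probabilities under $h$ and
$h'$ differ by a factor of at most $e^{\eps t}$.

\subsection{Pseudorandom Generators}

Only the computational lower bounds use the following assumption.

\begin{assumption}[Exponentially secure generators]
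\label{ass:prg}
There is a constant $c\in(0,1]$ such that, for every polynomially bounded
$k=k(\lambda)$, there is a polynomial-time function
$G:\{0,1\}^\lambda\to\{0,1\}^k$ with the following property. For all large
$\lambda$, no circuit of size $2^{c\lambda}$ distinguishes $G(w)$, for uniform
$w$, from a uniform string with advantage greater than $2^{-c\lambda}$.
\end{assumption}

\section{Decoy Records}
\label{sec:decoys}

We begin with a generic transformation, which we use in two settings. In the
\emph{signed} setting, the inputs are $\cH=\bbZ^{\cX}$ and the allowed steps are
$U=\{\pm e_x:x\in\cX\}$. In the \emph{positive} setting,
$\cH=\bbZ_{\ge0}^{\cX}$ and $U=\{e_x:x\in\cX\}$.

Pure DP bounds the first differences of the log-likelihood of a transcript. Our
transformation needs only a one-sided bound on its second differences.

\begin{definition}[Curvature]
\label{def:curvature}
Let $p_h$ be the transcript density of a mechanism on input $h\in\cH$. The
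mechanism has curvature at most $\rho$ if, for every analyst, $h\in\cH$, $u\in U$
and transcript $y$,
\[
    p_{h+u}(y)^2\le e^{2\rho}\,p_h(y)\,p_{h+2u}(y).
\]
\end{definition}

The density of a transcript is the product of the conditional densities of its
answers. Hence, if each of $k$ rounds has curvature at most $\rho_0$ for every
history, then the interaction has curvature at most $k\rho_0$. In our
applications $\rho_0$ is of the order of the \emph{square} of the typical privacy
loss of one round. This is the source of the square-root savings.

\begin{algorithm}[ht]
\caption{Running a mechanism $\cM$ with decoys}
\label{alg:decoys}
\begin{algorithmic}[1]
\REQUIRE Input $h$; parameters $\rho>0$, $\beta\in(0,1/2]$ and $L\ge\ln(2N/\beta)$
\STATE $\Delta\gets\lceil\sqrt{L/\rho}\,\rceil$
\STATE Draw $J\in\{0,1,2,\ldots\}$ with $\Pr[J=j]=(1-\beta)\beta^j$
\STATE Draw $u_1,\ldots,u_J$ independently and uniformly from $U$
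\STATE $Z\gets\Delta\,(u_1+\cdots+u_J)$
\STATE Run $\cM$ on $h+Z$, keeping $Z$ secret and fixed for all rounds
\end{algorithmic}
\end{algorithm}

With probability $1-\beta$ we have $J=0$, and Algorithm~\ref{alg:decoys} runs
$\cM$ on the true input. The expected number of decoys is at most one.

\begin{theorem}
\label{thm:decoys}
Suppose that $\cM$ has curvature at most $\rho$, and let $q_h$ be the transcript
density of Algorithm~\ref{alg:decoys}. Then, for all $h\in\cH$, $u\in U$ and $y$,
\[
    q_{h+u}(y)\le e^{2\sqrt{\rho L}}\,q_h(y).
\]
In the signed setting, Algorithm~\ref{alg:decoys} is therefore
$2\sqrt{\rho L}$-DP.
\end{theorem}

\paragraph{Proof sketch.}
The first decoy equals $u$ with probability at least $e^{-L}$, so
$q_{h+\Delta u}\le e^Lq_h$. The average slope of $t\mapsto\ln q_{h+tu}(y)$ on
$[0,\Delta]$ is thus at most $L/\Delta$. By H\"older's inequality, the curvature
bound survives averaging over $Z$, so the first slope exceeds the average by at
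most $\rho(\Delta-1)$. Our choice of $\Delta$ balances the two terms.
\hfill$\square$

\section{Counting Queries}
\label{sec:queries}

\subsection{Algorithms}

The Gaussian mechanism answers a sum query $f$ with
$f(h)+\mathcal N(0,\sigma^2I)$. This makes sense for signed histograms, and one
round has curvature at most $1/(2\sigma^2)$. Theorem~\ref{thm:decoys} then gives
the following.

\begin{theorem}
\label{thm:gaussian}
Let $\eps>0$, $\beta\in(0,1/2]$, $L\ge\ln(2N/\beta)$ and
$\sigma\ge\sqrt{2kL}/\eps$. The Gaussian mechanism for $k$ adaptive sum queries,
run with signed decoys of weight $\Delta=\lceil2L/\eps\rceil$, is $\eps$-DP. With
probability $1-\beta$, its transcript is that of the ordinary Gaussian mechanism.
For counting queries, the same holds with discrete Gaussian noise.
\end{theorem}

Pure DP is sensitive to events of exponentially small probability, so numerical
precision and time limits need some care. The next statement holds on a finite
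computer with a worst-case time bound.

\begin{theorem}
\label{thm:counting}
For all $\eps\in(0,1]$ and $\gamma\in(0,1/2)$, there is an $\eps$-DP mechanism for
$k$ adaptive counting queries on $\{0,1\}^d$ that is $(\tau,\gamma)$-useful with
\[
    \tau=O\!\left(\frac1\eps\sqrt{k\,\bigl(d+\log(1/\gamma)\bigr)\log(k/\gamma)}\right).
\]
It uses only fair coins. Its worst-case running time is polynomial in $n$, $k$,
$d$, $1/\eps$, $\log(1/\gamma)$ and the size of the queries.
\end{theorem}

\paragraph{Proof sketch.}
Use Theorem~\ref{thm:gaussian} with discrete noise, and clamp the answers to
$\{0,\ldots,n\}$. Truncating the samplers changes each transcript probability by
an exponentially small amount. A small chance of answering uniformly at random
turns this additive change into a multiplicative one.
\hfill$\square$

\paragraph{Convex optimization.}
Because Theorem~\ref{thm:gaussian} allows adaptive vector queries, it also applies
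to noisy gradient descent. The optimal excess empirical risk in dimension $m$
under pure DP is $\Theta(\min\{1,m/(\eps n)\})$ when the universe is
unrestricted~\citep{BST14}. We obtain a smaller risk, efficiently, when the model
has many more parameters than a record has bits.

\begin{corollary}
\label{cor:erm}
Let $\eps\in(0,1]$ and $n\ge2$. For each $x\in\{0,1\}^d$, let $\ell(\cdot,x)$ be
convex on the unit ball of $\bbR^m$, with an oracle for subgradients of norm at
most one. There is an $\eps$-DP algorithm, using $n^2$ steps of noisy gradient
descent, whose expected excess average loss on every dataset of $n$ records is
$O\bigl(\sqrt{m(d+\log n)}/(\eps n)\bigr)$.
\end{corollary}

\subsection{Lower Bounds}

\citet{HT10} and \citet{De12} proved information-theoretic lower bounds of order
$\sqrt{kd}/\eps$ for datasets of unrestricted size. Such bounds cannot settle our
question. Indeed, the inefficient $\eps$-DP mechanism of \citet{BLR08} has error
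$O(n^{2/3}(d\log k/\eps)^{1/3})$, which is $o(n)$ as soon as
$n\gg d\log k/\eps$. We show that the bound nevertheless holds for efficient
algorithms, all the way up to the trivial error $\Theta(n)$.

\begin{theorem}
\label{thm:lower}
Under Assumption~\ref{ass:prg}, there is a constant $c_0>0$ such that the
following holds. Let $k,n$ be polynomially bounded functions of $d$ and let
$\eps=\eps(d)\in(0,1]$, with $k\ge64d$ and $n\ge d/\eps$. Every $\eps$-DP
algorithm for $k$ counting queries on $\{0,1\}^d$ that runs in expected polynomial
time fails to be
\[
    \left(c_0\min\left\{n,\frac{\sqrt{kd}}{\eps}\right\},\ \frac13\right)\text{-useful}
\]
for all large $d$. This holds even if the algorithm receives all queries at once
and has polynomial advice.
\end{theorem}

\paragraph{Proof sketch.}
The dataset consists of $s=O(\sqrt{k/d})$ secret seeds, each repeated
$t=\Theta(d/\eps)$ times. Query $j$ uses seed $i$ to unmask entry $(i,j)$ of a
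random Boolean matrix. If the error is at most $st/8$, the answers correlate with
some fixed row $i$ with probability at least $1/(2s)$. Now delete the $t$ copies
of seed $i$. By group privacy, the correlation still appears with probability at
least $e^{-\eps t}/(2s)$. Without the seed, however, an efficient algorithm
produces it with probability only $2^{-\Omega(d)}$. These bounds conflict when
$\eps t$ is a small multiple of $d$.
\hfill$\square$

\medskip
Theorems~\ref{thm:counting} and~\ref{thm:lower} match up to a factor of
$O(\sqrt{\log k})$. For the separation from approximate DP, take $\eps=1$,
$k=d^3$ and $n=\lceil d^{7/4}\rceil$. The Gaussian mechanism has error $o(n)$ with
$\delta=2^{-d^{1/4}}$, and the mechanism of \citet{BLR08} has error $o(n)$ with
$\delta=0$. By Theorem~\ref{thm:lower}, an algorithm that is both efficient and
pure has error $\Omega(n)$.

\section{Composition of Arbitrary Algorithms}
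\label{sec:composition}

We now let the analyst submit, in round $j$, any $1$-DP algorithm $A_j$ with a
countable output set. The goal is to run each $A_j$ on as much of the data as
possible.

\begin{definition}[Rate]
A composition mechanism has rate $\kappa$ and failure probability $\beta$ if the
following holds for every dataset and all fixed $A_1,\ldots,A_k$. There are
$\kappa$-subsamples $S_1,\ldots,S_k$ of the dataset, not necessarily independent,
such that the transcript is within total variation distance $\beta$ of
$(A_1(S_1),\ldots,A_k(S_k))$, where each $A_j$ uses fresh coins.
\end{definition}

Basic composition and amplification by subsampling~\citep{KLNRS11} give an
$\eps$-DP mechanism of rate $\Theta(\eps/k)$.

\subsection{Upper Bound}

A general algorithm cannot be run on a negative number of records, so only
positive decoys are available. They bound the increase in a transcript's
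probability when a record is added. To bound the decrease, we discard records at
random once, before the interaction starts.

\begin{algorithm}[ht]
\caption{Composition with decoys}
\label{alg:composition}
\begin{algorithmic}[1]
\REQUIRE Dataset $h$; parameters $k$, $\eps\in(0,1]$, $\beta\in(0,1/2]$ and $L\ge\ln(2N/\beta)$
\STATE Let $h'$ be an $(\eps/2)$-subsample of $h$
\STATE Draw $Z$ as in Algorithm~\ref{alg:decoys}, in the positive setting, with $\rho=1/(4L)$
\STATE $\eta\gets1/(5\sqrt{kL})$
\FOR{$j=1$ to $k$}
    \STATE Receive $A_j$, draw a fresh $\eta$-subsample $S_j$ of $h'+Z$, and release $A_j(S_j)$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:composition}
Algorithm~\ref{alg:composition} is $\eps$-DP for adaptively chosen $1$-DP
algorithms $A_1,\ldots,A_k$. It has rate $\eps/(10\sqrt{kL})$ and failure
probability $\beta$. Apart from one call to each $A_j$, it runs in expected
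polynomial time.
\end{theorem}

\paragraph{Proof sketch.}
In the second difference of the likelihood of one round, the terms of first order
in $\eta$ cancel. Each round therefore has curvature at most $6\eta^2$, whatever
$A_j$ does. By Theorem~\ref{thm:decoys}, adding a record to $h'$ multiplies the
probability of any transcript by at most $e$. A record of $h$ enters $h'$ with
probability $\eps/2$, so its overall effect is a factor between $1-\eps/2$ and
$1+(e-1)\eps/2$.
\hfill$\square$

\medskip
For statistical tasks, the theorem gives a direct-sum bound on sample complexity.

\begin{corollary}
\label{cor:direct-sum}
Let $B_1,\ldots,B_k$ be algorithms on $n_0$ records, each $1$-DP with respect to
replacing a record. Suppose that $B_j$ solves task $j$ with probability at least
$1-\gamma_j$ on $n_0$ independent samples from a distribution $P$ on $\cX$. For
$\eps\in(0,1]$ and $\beta\in(0,1/2]$, there is an $\eps$-DP algorithm, not
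depending on $P$, that solves all $k$ tasks with probability at least
$1-2\beta-\sum_j\gamma_j$ from
\[
    O\!\left(\bigl(n_0+\log(k/\beta)\bigr)\,\frac{\sqrt{k\log(N/\beta)}}{\eps}\right)
\]
samples. It is efficient if the $B_j$ are.
\end{corollary}

The tasks in this corollary are fixed in advance. If they are chosen adaptively,
privacy still holds, and with probability $1-\beta$ each $S_j$ is a fresh
subsample of $h'$. Accuracy with respect to $P$ then needs a separate
generalization argument, as it does under approximate DP.

\subsection{Lower Bound}

A noisy count is one possible choice of $A_j$. Theorem~\ref{thm:lower} therefore
shows that our rate is optimal for efficient mechanisms, up to a factor of
$O(\log k)$.

\begin{corollary}
\label{cor:rate-lower}
Suppose that Assumption~\ref{ass:prg} holds, and let $k\ge64d$ and $1/\eps\ge1$ be
polynomially bounded in $d$. Consider an $\eps$-DP composition mechanism on
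$\{0,1\}^d$ that has failure probability $1/6$ and runs in expected polynomial
time when the $A_j$ do. Its rate is $O(\eps\log k/\sqrt{kd})$.
\end{corollary}

\subsection{Composition Without Subsampling}

Theorem~\ref{thm:gaussian} uses the full dataset in every round. One might hope to
do the same for $k$ arbitrary $\eps_0$-DP algorithms, with total loss
$O(\eps_0\sqrt{k\log N})$. A packing argument in the style of \citet{De12} rules
this out, regardless of running time.

\begin{proposition}
\label{prop:no-subsampling}
For all large $N$, there are $k=\Theta(N)$ algorithms, each $\eps_0$-DP with
$\eps_0=O(\log N/N)$, with the following property. If an $\eps$-DP mechanism is
within total variation distance $1/4$ of their joint output on every dataset, then
$\eps=\Omega(1)$.
\end{proposition}

Here $\eps_0\sqrt{k\log N}=\tilde O(N^{-1/2})$, while basic composition gives
$k\eps_0=O(\log N)$.

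\section{Conclusion}

In polynomial time, pure DP behaves like approximate DP with $\delta$ about
$2^{-d}$, both for counting queries and for subsampled composition. The value
$2^{-d}$ is the probability of guessing a record. Guessing is enough to remove
$\delta$, and under Assumption~\ref{ass:prg} an efficient algorithm cannot do
substantially better.

Three questions remain. The first is whether the logarithmic gaps between our
upper and lower bounds can be closed. The second is whether the initial subsample
in Algorithm~\ref{alg:composition} can be removed, so that the rounds see
independent subsamples of the full dataset. The third concerns long records, for
which uniform guesses are expensive. For which structured query families can an
efficiently samplable decoy distribution replace $d$ by a smaller quantity?

\appendix

\section{Additional Details for Decoy Records}

This appendix proves Theorem~\ref{thm:decoys}. We first turn the curvature bound
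into an interpolation inequality, and then combine it with the probability of a
correct guess.

\begin{lemma}[Interpolation]
\label{lem:interpolation}
If a mechanism has curvature at most $\rho$, then for all $h\in\cH$, $u\in U$, $y$
and integers $\Delta\ge2$,
\[
    p_{h+u}(y)\le e^{\rho(\Delta-1)}\,p_h(y)^{1-1/\Delta}\,p_{h+\Delta u}(y)^{1/\Delta}.
\]
\end{lemma}

\begin{proof}
For integers $t\ge0$, let $a_t=p_{h+tu}(y)$. Then
$a_t^2\le e^{2\rho}a_{t-1}a_{t+1}$ for all $t\ge1$. The claim is trivial if
$a_1=0$. Otherwise, these inequalities show that $a_0,a_2>0$, and by induction that
every $a_t$ is positive. Set $g(t)=\ln a_t+\rho t^2$. For $t\ge1$,
\[
    g(t-1)-2g(t)+g(t+1)\ge-2\rho+2\rho=0.
\]
The sequence $g$ is convex, so $g(1)\le(1-1/\Delta)g(0)+g(\Delta)/\Delta$. This
reads
\[
    \ln a_1+\rho\le(1-1/\Delta)\ln a_0+(\ln a_\Delta)/\Delta+\rho\Delta,
\]
which is the claim.
\end{proof}

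\begin{proof}[Proof of Theorem~\ref{thm:decoys}]
Fix the analyst, $h$, $u$ and $y$, and omit $y$ from the notation. The vector $Z$
is drawn before the interaction and independently of $h$, and $h+Z\in\cH$. Hence
$q_h=\E_Z[p_{h+Z}]$.

The event that $J\ge1$ and $u_1=u$ has probability $\beta/|U|\ge e^{-L}$. Since
$J$ is geometric, conditioned on this event $Z-\Delta u$ has the original
distribution of $Z$. Keeping only this event in the expectation gives
\begin{equation}
\label{eq:guess}
    q_h\ge e^{-L}q_{h+\Delta u}.
\end{equation}
If $\Delta=1$, then $L\le\rho$, so $L\le\sqrt{\rho L}$ and \eqref{eq:guess} proves
the theorem. If $\Delta\ge2$, apply Lemma~\ref{lem:interpolation} at $h+Z$, then
H\"older's inequality, and then~\eqref{eq:guess}:
\begin{align*}
    q_{h+u}
    &\le e^{\rho(\Delta-1)}\,
      \E_Z\!\left[p_{h+Z}^{1-1/\Delta}\,p_{h+Z+\Delta u}^{1/\Delta}\right]\\
    &\le e^{\rho(\Delta-1)}\,q_h^{1-1/\Delta}\,q_{h+\Delta u}^{1/\Delta}\\
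    &\le e^{\rho(\Delta-1)+L/\Delta}\,q_h.
\end{align*}
Since $\Delta-1\le\sqrt{L/\rho}\le\Delta$, each term in the exponent is at most
$\sqrt{\rho L}$. In the signed setting, $U$ contains both the addition and the
removal of every record. Integrating over a set of transcripts then gives DP.
\end{proof}

\section{Additional Details for Counting Queries}

We first analyze the ideal mechanism, then its finite implementation and the
application to optimization. The lower bound comes last.

\subsection{Upper Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:gaussian}]
Fix a history, which determines the next query $f$. On input $h\in\bbZ^{\cX}$, the
density of the next answer $a$ is proportional to
$\exp(-\|a-f(h)\|_2^2/(2\sigma^2))$. The normalizing constant does not depend on
$h$. This is also true for discrete Gaussian noise and a counting query, because
$f(h)$ is then an integer.

For $u\in U$, put $r=a-f(h)$ and $v=f(u)$, so that $\|v\|_2\le1$. We have
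\[
    \|r\|_2^2+\|r-2v\|_2^2-2\|r-v\|_2^2=2\|v\|_2^2\le2.
\]
Thus the conditional densities satisfy
$p_{h+u}(a)^2\le e^{1/\sigma^2}p_h(a)p_{h+2u}(a)$. The $k$ rounds together have
curvature at most $k/(2\sigma^2)\le\eps^2/(4L)$. Apply Theorem~\ref{thm:decoys}
with $\rho=\eps^2/(4L)$, for which $\Delta=\lceil2L/\eps\rceil$ and
$2\sqrt{\rho L}=\eps$. Finally, $J=0$ with probability $1-\beta$.
\end{proof}

The passage to a finite computer uses a standard mixing step; compare
\citet{BV18}. We also use the tail bound
$\Pr[|W|\ge\tau]\le2e^{-\tau^2/(2\sigma^2)}$ for a discrete Gaussian $W$ with
parameter $\sigma$~\citep{CKS20}.

\begin{proof}[Proof of Theorem~\ref{thm:counting}]
We may round $\eps$ down to a power of two. Let $\beta\in(\gamma/8,\gamma/4]$ be a
power of two, and set
\[
    L=d+1+\log_2(1/\beta),\qquad
    \sigma=\left\lceil\frac{2\sqrt{2kL}}{\eps}\right\rceil,\qquad
    M=(n+1)^k,\qquad
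    \xi=\frac{\eps\beta}{8M}.
\]
The \emph{ideal} mechanism flips a coin of bias $\beta$ at the start. On heads, it
answers every query with an independent uniform element of $\{0,\ldots,n\}$. On
tails, it runs the discrete mechanism of Theorem~\ref{thm:gaussian} with privacy
parameter $\eps/2$, and clamps each answer to $\{0,\ldots,n\}$. The ideal
mechanism is $(\eps/2)$-DP, and its transcript probabilities satisfy
$r_h(y)\ge\beta/M$ for all $y\in\{0,\ldots,n\}^k$.

The \emph{actual} mechanism differs in two ways. First, it caps $J$ at
$\lceil\log_2(2/\xi)\rceil$, which matters with probability at most $\xi/2$.
Second, it draws each noise value from a table of dyadic probabilities within total
variation distance $\xi/(2k)$ of the discrete Gaussian. By the tail bound, a table
with $O(\sigma\sqrt{\log(k/\xi)})$ entries of $O(\log(k\sigma/\xi))$ bits suffices.
Since $\log(1/\xi)=O(k\log(n+1)+\log(1/(\eps\gamma)))$, the worst-case running
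time is polynomial. Each query is evaluated only on the records and the decoys.

The two mechanisms can be coupled to agree with probability at least $1-\xi$. The
actual transcript probabilities $\tilde r_h$ therefore satisfy
$|\tilde r_h(y)-r_h(y)|\le\xi\le(\eps/8)\,r_h(y)$. For neighbors $h,h'$,
\[
    \frac{\tilde r_h(y)}{\tilde r_{h'}(y)}
    \le e^{\eps/2}\cdot\frac{1+\eps/8}{1-\eps/8}\le e^\eps.
\]

For usefulness, take $\tau=\sigma\sqrt{2\ln(2k/\beta)}$. An error larger than
$\tau$ requires that the coupling fails, the coin shows heads, $J\ge1$, or some
noise value exceeds $\tau$ in absolute value. Each of these four events has
probability at most $\beta\le\gamma/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:erm}]
We use the standard guarantee for projected stochastic subgradient descent on the
unit ball. Given conditionally unbiased subgradient estimates with second moment
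at most $V$, the average of $k$ iterates has expected excess loss
$O(\sqrt{V/k})$~\citep{NJLS09}.

Take $k=n^2$, $\beta=1/n$, $L=\ln(2^{d+1}n)$ and $\sigma=\sqrt{2kL}/\eps$. At each
iterate, submit the sum query that maps $x$ to the subgradient of $\ell(\cdot,x)$
at that iterate, and divide the answer by the public parameter $n$. The algorithm
is $\eps$-DP by Theorem~\ref{thm:gaussian}. Conditioned on $J=0$, the estimates
are unbiased and $V\le1+m\sigma^2/n^2=1+2mL/\eps^2$. The expected excess loss is
then $O(\sqrt{mL}/(\eps n))$. The excess loss never exceeds $2$, so the event
$J\ge1$ adds at most $2/n$.
\end{proof}

\subsection{Computational Lower Bound}

We first isolate the fingerprinting argument. Draw a matrix
$b\in\{0,1\}^{s\times k}$ with independent columns as follows. Choose $B_j$
uniformly from $\{0,\ldots,s\}$, and let column $j$ be a uniformly random vector
with exactly $B_j$ ones. For $z\in\{-1,0,1\}^k$, define the score of row $i$ by
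\[
    T_i(z,b)=\sum_{j=1}^kz_j\,(b_{ij}-\mu_{ij}),
    \qquad
    \mu_{ij}=\frac{B_j-b_{ij}+1}{s+1}.
\]
Note that $\mu_{ij}$ depends only on the rows other than $i$. Given estimates
$\hat B_1,\ldots,\hat B_k$, their \emph{rounding} is the vector $z$ with $z_j=1$ if
$\hat B_j>5s/8$, $z_j=-1$ if $\hat B_j<3s/8$, and $z_j=0$ otherwise.

\begin{lemma}[Fingerprinting]
\label{lem:fingerprinting}
Let $s\ge1$ and $k\ge64$.
\begin{enumerate}
\item With probability at least $5/6$, the matrix $b$ has the following property.
Whenever $|\hat B_j-B_j|\le s/8$ for all $j$, the rounding $z$ satisfies
$T_i(z,b)\ge k/(16s)$ for some $i$.
\item If a random vector $z\in\{-1,0,1\}^k$ is independent of row $i$ given the
other rows, then $\Pr[T_i(z,b)\ge k/(16s)]\le\exp(-k/(128s^2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, summing over rows gives
\[
    \sum_{i=1}^s(b_{ij}-\mu_{ij})
    =B_j-\frac{sB_j-B_j+s}{s+1}
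    =\frac{2B_j-s}{s+1},
\]
and hence $\sum_iT_i(z,b)=\sum_jz_j(2B_j-s)/(s+1)$. If the estimates have error at
most $s/8$, every term of this sum is nonnegative. Call column $j$ \emph{extreme}
if $B_j<s/4$ or $B_j>3s/4$. In an extreme column $z_j\ne0$, so its term is at
least $s/(2(s+1))\ge1/4$. A column is extreme with probability
$2\lceil s/4\rceil/(s+1)\ge2/5$. By Hoeffding's inequality, at least $k/4$ columns
are extreme except with probability $e^{-2(0.15)^2k}\le1/6$. In that case
$\sum_iT_i(z,b)\ge k/16$, and some row has score at least $k/(16s)$.

For the second part, a given column with $B$ ones has probability
$1/((s+1)\binom sB)$. Suppose that the other rows have $B'$ ones in column $j$.
The odds that $b_{ij}=1$ are then
$\binom{s}{B'}/\binom{s}{B'+1}=(B'+1)/(s-B')$, so its conditional probability is
$(B'+1)/(s+1)=\mu_{ij}$. Given $z$ and the other rows, $T_i(z,b)$ is therefore a
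sum of $k$ independent centered variables, each in an interval of length at most
one. Hoeffding's inequality gives the bound $\exp(-2(k/(16s))^2/k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c$ and $G$ be as in Assumption~\ref{ass:prg}, with the output of $G$
truncated to $k$ bits. Set
\[
    \lambda=\lfloor d/2\rfloor,\qquad
    t=\left\lfloor\frac{c\lambda}{8\eps}\right\rfloor,\qquad
    s=\min\left\{\left\lfloor\frac nt\right\rfloor,
      \left\lfloor\sqrt{\frac{k}{128\lambda}}\right\rfloor\right\}.
\]
For large $d$, we have $t\ge1$ and $t=\Theta(d/\eps)$. The hypotheses $n\ge d/\eps$
and $k\ge64d$ give $s\ge1$. Moreover, $st\le n$, and
$st/8\ge c_0\min\{n,\sqrt{kd}/\eps\}$ for a constant $c_0>0$ that depends only on
$c$. Suppose, for a contradiction, that an $\eps$-DP algorithm $\cM$ with expected
polynomial running time is $(st/8,1/3)$-useful for some sufficiently large $d$.

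\emph{The instance.} Draw $b$ as above and independent uniform seeds
$w_1,\ldots,w_s\in\{0,1\}^\lambda$. Let $g_{ij}=b_{ij}\oplus G(w_i)_j$. View a
record as a pair $(i,w)$, with an index of $d-\lambda$ bits and
$w\in\{0,1\}^\lambda$. There are enough indices, since $s$ is polynomial in $d$.
Define
\[
    f_j(i,w)=
    \begin{cases}
        g_{ij}\oplus G(w)_j&\text{if }1\le i\le s,\\
        0&\text{otherwise.}
    \end{cases}
\]
These queries have polynomial-size circuits that are built from $g$ alone. The
dataset $h$ contains $t$ copies of $(i,w_i)$ for each $i\le s$, so
$f_j(h)=tB_j$.

For an execution of $\cM$ on these queries, divide the answers by $t$ and let $z$
be their rounding. Let $E_i$ be the event that $T_i(z,b)\ge k/(16s)$. The
probabilities below are over $b$, the seeds and the coins of $\cM$, and a subscript
names the dataset given to $\cM$.

\emph{What privacy requires.} By usefulness and the first part of
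Lemma~\ref{lem:fingerprinting}, some $E_i$ occurs on input $h$ with probability at
least $2/3-1/6=1/2$. Fix $i$ with $\Pr_h[E_i]\ge1/(2s)$. Let $h^-$ be $h$ without
the $t$ copies of $(i,w_i)$. Apply group privacy for each fixed choice of $b$ and
the seeds, and then average. This gives
\begin{equation}
\label{eq:required}
    \Pr_{h^-}[E_i]\ge\frac{e^{-\eps t}}{2s}\ge\frac{e^{-c\lambda/8}}{2s}.
\end{equation}

\emph{What efficiency allows.} Let $\cM'$ be $\cM$, viewed as a Turing machine,
stopped after $\lfloor2^{c\lambda/3}\rfloor$ steps. If it is stopped, set $z=0$.
By Markov's inequality, this happens with probability at most
$\mathrm{poly}(d)\,2^{-c\lambda/3}$.

Consider the following test on a string $r\in\{0,1\}^k$. Draw $b$ and the seeds
other than $w_i$. Form $g$ as before, but with $g_{ij}=b_{ij}\oplus r_j$ in row
$i$. Run $\cM'$ on $h^-$ and the resulting queries, and accept if $E_i$ occurs. The
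test does not need $w_i$. A computation of $T$ steps has circuits of size
$O(T^2)$, so for each fixed value of its randomness the test is a circuit of size
at most $2^{c\lambda}$. Its advantage against $G$ is thus at most $2^{-c\lambda}$.

If $r=G(w_i)$, the test reproduces the execution of $\cM'$ on $h^-$. If $r$ is
uniform, row $i$ of $g$ is uniform and independent of $b$ and the other seeds.
Then $z$ is independent of row $i$ of $b$ given the other rows. By the second part
of Lemma~\ref{lem:fingerprinting}, the test accepts with probability at most
$\exp(-k/(128s^2))\le e^{-\lambda}$. Altogether, for large $d$,
\begin{equation}
\label{eq:allowed}
    \Pr_{h^-}[E_i]
    \le e^{-\lambda}+2^{-c\lambda}+\mathrm{poly}(d)\,2^{-c\lambda/3}
    \le2^{-c\lambda/4}.
\end{equation}
Since $e^{1/8}<2^{1/4}$ and $s$ is polynomial in $d$, the bounds
\eqref{eq:required} and~\eqref{eq:allowed} contradict each other for large $d$.
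\end{proof}

\section{Additional Details for Composition}

This appendix bounds the curvature of a subsampled algorithm and derives the
composition theorem from it. It then proves the two limitations stated in
Section~\ref{sec:composition}.

\subsection{Upper Bound}

\begin{lemma}[Curvature of subsampling]
\label{lem:subsampling}
Let $A$ be $1$-DP and let $\eta\le1/5$. In the positive setting, running $A$ on an
$\eta$-subsample has curvature at most $6\eta^2$.
\end{lemma}

\begin{proof}
Fix $h$, a record $x$ and an output $y$. Let $S$ be an $\eta$-subsample of $h$, and
put $\phi_i=\Pr[A(S+ie_x)=y]$ and $p_i=p_{h+ie_x}(y)$ for $i=0,1,2$. Each added
copy of $x$ is sampled independently, so
\[
    p_0=\phi_0,\qquad
    p_1=(1-\eta)\phi_0+\eta\phi_1,\qquad
    p_2=(1-\eta)^2\phi_0+2\eta(1-\eta)\phi_1+\eta^2\phi_2.
\]
Expanding gives $p_1^2-p_0p_2=\eta^2(\phi_1^2-\phi_0\phi_2)$. The privacy of $A$
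gives $\phi_1\le e\phi_0$, and clearly $p_0p_2\ge(1-\eta)^2\phi_0^2$. Therefore
\[
    p_1^2\le\left(1+\frac{e^2\eta^2}{(1-\eta)^2}\right)p_0p_2
    \le e^{12\eta^2}p_0p_2,
\]
where we used $e^2/(4/5)^2<12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:composition}]
Since $L\ge\ln4>1$, we have $\eta\le1/5$. Regard the loop of
Algorithm~\ref{alg:composition} as a mechanism whose input is $h'+Z$. Each history
determines the next algorithm, and each round uses a fresh subsample. By
Lemma~\ref{lem:subsampling}, the loop has curvature at most
$6k\eta^2=6/(25L)\le1/(4L)$. Let $q_{h'}$ be the transcript distribution given
$h'$. Theorem~\ref{thm:decoys}, with $\rho=1/(4L)$, gives
\[
    0\le q_{h'+e_x}(y)\le e\,q_{h'}(y)\qquad\text{for all }h',x,y.
\]

The full algorithm has transcript distribution $r_h=\E[q_{h'}]$, where $h'$ is an
$(\eps/2)$-subsample of $h$. With the same $h'$,
\[
    r_{h+e_x}=(1-\eps/2)\,\E[q_{h'}]+(\eps/2)\,\E[q_{h'+e_x}].
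\]
For $\eps\le1$, it follows that
\[
    e^{-\eps}r_h\le(1-\eps/2)\,r_h\le r_{h+e_x}
    \le\bigl(1+(e-1)\eps/2\bigr)r_h\le e^\eps r_h.
\]
This proves privacy.

The event $J=0$ has probability $1-\beta$ and is independent of $h'$. Conditioned
on it, each $S_j$ is a subsample of $h$ of rate $\eps\eta/2=\eps/(10\sqrt{kL})$.
Finally, $h'+Z$ has expected size at most $\|h\|_1+\lceil2L\rceil$, which gives the
running time. The privacy proof remains valid if the two sampling probabilities are
rounded down to rationals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:direct-sum}]
Define $A_j(S)$ as follows. If $|S|<n_0$, pad $S$ to size $n_0$ with copies of a
fixed record. Then run $B_j$ on $n_0$ of the records, drawn without replacement
and in random order.

The inputs to $B_j$ under $S$ and $S+e_x$ can be coupled to differ in at most one
position. If $|S|<n_0$, the new record takes the place of one padding record. If
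$|S|\ge n_0$, draw from $S+e_x$ and replace the new record, if it was drawn, by a
uniformly random undrawn record of $S$. Hence $A_j$ is $1$-DP.

Run Algorithm~\ref{alg:composition} with $L=\ln(2N/\beta)$ on
\[
    n=\left\lceil\bigl(2n_0+8\ln(k/\beta)\bigr)\frac{10\sqrt{kL}}{\eps}\right\rceil
\]
samples, and condition on $J=0$. Each $|S_j|$ is binomial with mean
$\mu\ge2n_0+8\ln(k/\beta)$, so $\Pr[|S_j|<n_0]\le e^{-\mu/8}\le\beta/k$. The sampled
positions are independent of the records. Thus, given $|S_j|\ge n_0$, the input to
$B_j$ consists of $n_0$ independent samples from $P$. A union bound completes the
proof.
\end{proof}

\subsection{Lower Bounds}

\begin{proof}[Proof of Corollary~\ref{cor:rate-lower}]
Let $\kappa$ be the rate and let $n=\lceil\sqrt{kd}/\eps\rceil$. By
Theorem~\ref{thm:lower}, no efficient $\eps$-DP algorithm is
$(c_0n/2,1/3)$-useful for large $d$. Given counting queries $f_1,\ldots,f_k$, let
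$A_j(S)=f_j(S)+W_j$, where $W_j$ is an integer with
$\Pr[W_j=w]\propto2^{-|w|}$. Each $A_j$ is efficient and $1$-DP.

Suppose that $\kappa n\ge C\log k$ for a large constant $C$. On a dataset $h$ with
at most $n$ records, $f_j(S_j)$ is binomial with mean $\kappa f_j(h)\le\kappa n$.
By Chernoff's bound and the geometric tail of $W_j$, both
$|f_j(S_j)-\kappa f_j(h)|$ and $|W_j|$ are at most $c_0\kappa n/8$ except with
probability $1/(6k)$. Multiply the answers of the composition mechanism by a close
rational approximation of $1/\kappa$, supplied as advice. All $k$ results then
have error at most $c_0n/2$ except with probability $1/6+1/6$, a contradiction.
Hence $\kappa<C\log k/n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:no-subsampling}]
Let $k=\lfloor N/10\rfloor$. By the Gilbert--Varshamov bound, there are datasets
$h^a\in\{0,1\}^{\cX}$, indexed by $a\in\{0,1\}^k$, with pairwise $\ell_1$ distance
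at least $N/4$. Define
\[
    F_j(h)=\min_{a:\,a_j=0}\|h-h^a\|_1-\min_{a:\,a_j=1}\|h-h^a\|_1.
\]
This function changes by at most $2$ between neighbors. Let
$\eps_0=8\ln(2k)/N$. The algorithm $A_j$ adds Laplace noise of scale $2/\eps_0$ to
$F_j(h)$ and outputs $1$ if the result is positive and $0$ otherwise. It is
$\eps_0$-DP.

We have $F_j(h^a)\ge N/4$ if $a_j=1$, and $F_j(h^a)\le-N/4$ if $a_j=0$. Thus
$A_j(h^a)\ne a_j$ with probability at most $\frac12e^{-\eps_0N/8}=1/(4k)$. A
mechanism as in the statement therefore outputs $a$ on $h^a$ with probability at
least $1/2$. By group privacy, it outputs each $a$ on the empty dataset with
probability at least $e^{-\eps N}/2$. These $2^k$ probabilities sum to at most one,
so $\eps\ge(k-1)\ln2/N=\Omega(1)$.
\end{proof}

\end{document}
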